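# The Higgs branch conjecture for gauge theories with full hypermultiplets and for quiver gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vertex algebra of every 4d $\mathcal N=2$ superconformal gauge theory with full hypermultiplets is strongly finitely generated, and that its associated variety is the Higgs branch. We prove the same for the boundary vertex algebras of all anomaly-free 3d $\mathcal N=4$ unitary quiver and abelian gauge theories. Both results follow from a theorem that reduces the conjecture, for an arbitrary gauge theory, to the $C_2$-cofiniteness of the residual theory at one point of the Higgs branch.

## 1. Introduction

Let $G$ be a complex reductive group, not necessarily connected. Let $(N,\omega)$ be a symplectic representation with moment map $\mu$, and let $P$ be an orthogonal representation. We call $(G,N,P)$ a *gauge datum* if the anomaly cancels:
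$$\operatorname{tr}_N(\xi\eta)-\operatorname{tr}_P(\xi\eta)=2\operatorname{tr}_{\mathfrak g}(\operatorname{ad}\xi\operatorname{ad}\eta)\qquad(\xi,\eta\in\mathfrak g).\tag{1}$$
Let $V=V(G,N,P)$ be the relative BRST cohomology, in all degrees, of the $\beta\gamma$-system on $N$ tensored with the free fermions on $P$. For $P=0$ this is the chiral algebra of a 4d $\mathcal N=2$ gauge theory [B+]. In general it is the boundary vertex algebra of an $A$-twisted 3d $\mathcal N=4$ gauge theory [CG].

Put $R_V=V/C_2(V)$. The *Higgs branch* is the reduced variety $\mathcal M=\mu^{-1}(0)/\!/G$. The Higgs branch conjecture of Beem–Rastelli [BR] and Beem–Ferrari [BF] identifies $\mathcal M$ with the associated variety $X_V=\operatorname{Spec}(R_V)_{\rm red}$. We consider the following strong form.

> **(H)** $V$ is strongly finitely generated, and the natural surjection $R_V\to\mathbb C[\mathcal M]$ has nilpotent kernel.

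Property (H) gives $X_V\cong\mathcal M$ as conical Poisson varieties. Since $\mathcal M$ has finitely many symplectic leaves [Lo], it also shows that $V$ is quasi-lisse in the sense of [AK].

**Previous results.** The conjecture has been established one family at a time.

- Arakawa, Ferrari and Möller [AFM] prove it for tori with unimodular charge matrix and $P\cong N$.
- Arakawa, Dai and Song [ADS] prove it for $SL_n$, $Sp_{2n}$ and $SO_n$ with matter in the defining representation.
- Arakawa [Ar] treats class $\mathcal S$ in genus zero.
- Riesen [Ri] determines the associated varieties of finite orbifolds.

In related work, [AKM] constructs a quasi-lisse algebra from a sheaf on the Hilbert scheme, He [He] treats strong generation for $\mathcal N=4$ $SU(n)$ Yang–Mills theory, and [CSYZ] constructs and studies the quiver algebras. To my knowledge, neither half of (H) was known for a general nonabelian gauge theory.

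**Theorem A.** *A gauge datum satisfies* (H) *in each of the following cases.*

1. *$P=0$ and $N\cong W\oplus W^*$ for some representation $W$.*
2. *$G=\prod GL(v_i)$ and $N$ is the cotangent bundle of the representation space of a framed quiver, loops allowed. Here $\mathcal M$ is the affine Nakajima quiver variety, and $P$ is any solution of* (1).
3. *Some closed orbit in $\mu^{-1}(0)$ has a stabilizer with abelian Lie algebra.*

Case 1 consists of all 4d Lagrangian superconformal theories with full hypermultiplets. It includes $\mathcal N=4$ Yang–Mills theory for every gauge group. Case 3 includes all abelian theories, with arbitrary charges, and the class $\mathcal S$ theories of type $A_1$ in every genus.

To state the general theorem, let $y\in\mu^{-1}(0)$ have a closed orbit and stabilizer $\Gamma$. Write
$$N_y=(\mathfrak gy)^\perp/\mathfrak gy=U\oplus N',\qquad U=N_y^\Gamma .$$
Then $(\Gamma,N',P)$ is again a gauge datum, the *residual datum* at $y$. Put $V_y=V(\Gamma,N',P)$.

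**Theorem B.** *If $V_y$ is $C_2$-cofinite for one such $y$, then $(G,N,P)$ satisfies* (H).

One can always choose $y$ so that the residual Higgs branch is a point (§7). The conjecture for all gauge data is therefore reduced to the data with $\mathfrak g$ nonabelian and $\mathcal M$ a point. I do not settle that case. For $P=0$ and $G$ connected semisimple, the classification in [CDR] lists one infinite series and three sporadic examples of it.

**Idea of the proof.** If (H) fails, $V$ contains vectors $\psi$ of arbitrarily large weight $n$ on which all fields have small poles. We insert next to $\psi$ the irregular vector (in the sense of [Ga]) attached to $y$, and let $n\to\infty$. The limit is a holomorphic disc in $\mathcal M$ through the origin. A slice theorem, motivated by the Higgsing picture of [BMR], shows that the stress tensor becomes the Liouville form along this disc. A Schwarz-type inequality then shows that the disc needs more energy than $\psi$ has.

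## 2. The BRST complex

For $e$ of weight $h$ we write $Y(e,z)=\sum e_mz^{-m-h}=\sum e_{(j)}z^{-j-1}$. The Li filtration $F^pV$ is spanned by normally ordered products containing at least $p$ derivatives. Its associated graded is generated by $R_V$ as a differential algebra, and $V$ is strongly finitely generated if and only if $R_V$ is finitely generated [Li].

Fix a maximal compact subgroup $K\subset G$. Choose coordinates $x=(\beta_i,\gamma_i)$ on $N$ with $\omega=\sum d\beta_i\wedge d\gamma_i$ such that $K$ preserves $|x|^2=\sum|\beta_i|^2+|\gamma_i|^2$. Then $|\omega(x,x')|\le|x||x'|$. We also use orthonormal bases of a $K$-stable Euclidean form of $P$, and of $i\operatorname{Lie}K$ with a $K$-invariant inner product.

The absolute complex $\tilde C$ is freely generated by even fields $x$ and odd fields $\theta,b,c$, of weights $\frac12,\frac12,1,0$. Here $\theta$ is the fermion on $P$, and each of $\gamma_i(z)\beta_i(w)$, $\theta_i(z)\theta_i(w)$, $b^i(z)c^i(w)$ has singular part $1/(z-w)$. Normal ordering identifies $\tilde C$ with the differential polynomials in these variables. The differential $Q$ is the zero mode of a cubic field. Up to sign conventions,
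$$Qx=c\cdot x,\quad Q\theta=c\cdot\theta,\quad Qc=\tfrac12[c,c],\quad Qb=\mu(x)+J^P+c\cdot b,\tag{2}$$
where $J^P$ is the fermion current.

Let $\mathbb F\subset\tilde C$ consist of the polynomials not involving undifferentiated $c$. The relative complex is $C=\mathbb F^G$, and $V=H(C,Q)$. The conformal vector $T$ is a cocycle. It equals $\frac12\omega(\partial x,x)$ plus terms $\partial\theta\,\theta$ and $\partial c\,b$.

### Hodge theory

Define the *$k$-degree* of a monomial as the number of derivatives on $x,b,c$ plus its weight in $\theta$. Then $Q=Q_0+Q_1$, where $Q_j$ raises $k$ by $j$. The operator $Q_0$ is the derivation of the polynomial ring in $\partial^jx,\partial^jb,\partial^jc$ given by (2) with $J^P$ omitted, plus $\sum_{j\ge0}(\partial^jc/j!)J^P_j$.

Give $\mathbb F$ the $K$-invariant positive definite Hermitian form for which
$$\beta_{-r}^\dagger=\gamma_r,\quad \gamma_{-r}^\dagger=-\beta_r,\quad\theta_{-r}^\dagger=\theta_r\quad(r>0),\qquad c_j^\dagger=b_{-j}/|j|\quad(j\neq0).$$
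Split each mode of a matter current as $J_m=A_m+B_m$. Here $B_m$ collects the terms with two bosonic creators or two bosonic annihilators. For a Hermitian generator, $A_m^\dagger=A_{-m}$ and $B_m^\dagger=-B_{-m}$.

The next lemma is due to Beem and Garner [BG], extending [FGZ]. We recall the proof in the form we need.

**Lemma 1.** *The space $\mathcal H=\ker Q_0\cap\ker Q_0^\dagger\subset C$ is the orthogonal complement of $QC$ in $\ker Q$. In particular, every $k$-homogeneous class in $H(C,Q_0)$ has a $k$-homogeneous representative killed by $Q$.*

*Proof.* The structure constants $f^{ijl}$ are imaginary and totally antisymmetric. On $C$, with sums over $m,n>0$,
$$Q_0=\sum(c_{-m}A_m+c_mB_{-m})-\sum f^{ijl}\big(\tfrac12c^i_{-m}c^j_{-n}b^l_{m+n}+c^i_{-m}c^j_{m+n}b^l_{-n}\big),$$
and $Q_1$ is obtained by negating all mode indices. The operator $\Lambda=\sum b_{-m}b_m/m$ commutes with $b_j$ and satisfies $[\Lambda,c_j]=-b_j/j$.

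We claim that $[\Lambda,Q_0]=Q_1^\dagger$. For the matter terms this is immediate. The ghost terms on both sides equal
$$-\sum f^{ijl}\Big(\tfrac{n}{m(m+n)}\,b^i_{-m}c^j_{-n}b^l_{m+n}+\tfrac{m+n}{2mn}\,b^i_{-m}b^j_{-n}c^l_{m+n}\Big).$$
Negating indices gives $[\Lambda,Q_1]=-Q_0^\dagger$. Applying $[\Lambda,\cdot]$ to $\{Q_0,Q_1\}=0$ now gives $\{Q_0,Q_0^\dagger\}=\{Q_1,Q_1^\dagger\}$. Hence $Q$ and $Q^\dagger$ kill $\mathcal H$. Finally, $\dim H(C,Q)\le\dim H(C,Q_0)=\dim\mathcal H$ in each weight. ∎

We give $V\cong\mathcal H$ the induced norm, which is the quotient norm on $\ker Q/QC$.

### Vacua

For $v\in\tilde C$, let $\bar v\in\mathbb C[N]$ be obtained by setting all variables other than undifferentiated $x$ to zero. For $y\in\mu^{-1}(0)$ put $\varphi_y(v)=\bar v(y)$. We write $O(\zeta^{-d})$ for a series containing only powers $\zeta^j$ with $j\le-d$.

**Lemma 2.**

1. *If $u$ is a monomial in $x-y,\theta,b,c$ with $r$ factors and $j$ derivatives, then $\varphi_y\circ Y(u,\zeta)=O(\zeta^{-r-j})$. Moreover $\varphi_yQ=0$.*
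2. *Put $\mathcal D^d=\{v\in V:\varphi_y\circ Y(v,\zeta)=O(\zeta^{-d})\}$. Then $\mathcal D^0=V$, and $u_{(-1)}\mathcal D^d\subset\mathcal D^{d+1}$ whenever $\varphi_y(u)=0$.*
3. *Every element of $\mathbb C[N]^G$ is $\bar v$ for a cocycle $v\in C$. Every invariant in the ideal $(\mu)$ is $\bar v$ for a coboundary $v$.*

*Proof.* The shift $x\mapsto x-y$ is an automorphism of $\tilde C$. In the shifted variables $\varphi_y$ is the constant term, so it kills the image of every creation mode. This gives the estimate in 1. Since $\mu(y)=0$, every monomial of the shifted BRST current has at least two factors. So $\varphi_yQ=0$.

By 1, $\varphi_y\circ Y(u,\zeta)=\varphi_y(u)\varphi_y+O(\zeta^{-1})$. Part 2 follows from this and the formula for a normally ordered product.

An invariant in $(\mu)$ equals $Q_0w=\overline{Qw}$ for some $w\in C$ linear in $b$ with coefficients in $\mathbb C[N]$. Any invariant is the sum of such an element and an element of $\mathcal H$. This proves 3. ∎

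Thus $v\mapsto\bar v$ induces the graded surjection $R_V\to\mathbb C[\mathcal M]$ appearing in (H). It is Poisson on even elements.

The invariant bilinear form of $\mathbb F$ is nondegenerate on $C$, and $Q$ is skew-adjoint for it. So $V$ has a nondegenerate invariant form, is simple, and is spanned by derivatives of quasi-primary vectors; see also [BG]. For $e$ quasi-primary of weight $h$, the adjoint of $Y(e,\zeta)$ is
$$(i/\zeta)^{2h}\,Y(e,1/\zeta),\tag{3}$$
up to the Koszul sign.

On $\mathbb F$, the functional $\varphi_y$ is the constant term composed with $\exp(y\cdot\partial/\partial x)$. So it is the pairing with $\exp\hat y$, where $\hat y$ is a linear combination of the $\beta_i,\gamma_i$ depending linearly on $y$. On $V$ it is therefore the pairing with the *irregular vector*
$$\Phi_y=\int_K\exp(g\hat y)\,dg\ \in\ \prod_hV_h.\tag{4}$$
The homogeneous components of this integral are cocycles because $\varphi_yQ=0$.

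## 3. The vertex algebra near a point

Fix $y\in\mu^{-1}(0)$ with closed orbit. Its stabilizer $\Gamma$ is reductive. Choose $\Gamma$-stable decompositions
$$\mathfrak g=\mathfrak h\oplus\mathfrak m,\qquad N=N_y\oplus O\oplus O'.$$
Here $\mathfrak h=\operatorname{Lie}\Gamma$, the spaces $O=\mathfrak gy\cong\mathfrak m$ and $O'$ are isotropic and dual to each other, and $N_y$ is orthogonal to both. Write
$$x=y+s+o+q,\qquad s=(t,s')\in U\oplus N',\qquad b=b_{\mathfrak h}+b_{\mathfrak m},\qquad c=c_{\mathfrak h}+c_{\mathfrak m}.$$
The equation $\mu_{\mathfrak m}(y+s+q)=0$ has a unique solution germ $q=q(s)$. It is equivariant and vanishes to second order at $0$. Moreover $\mu_{\mathfrak h}(y+s+q)=\mu_{\mathfrak h}(s)$.

**Proposition 3 (slice theorem).** *Let $0<\varepsilon\le\frac18$ be rational. There is a decreasing filtration $\mathcal S^aV$, indexed by a discrete set of numbers $a\ge0$, such that*
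$$(\mathcal S^a)_{(j)}\mathcal S^{a'}\subset\mathcal S^{a+a'-j-1},\qquad\mathcal S^aV\subset\mathcal D^a,\qquad\operatorname{gr}V\cong\mathbb C[\partial^jt]_{j\ge0}\otimes V_y .$$
*The first tensor factor is a commutative vertex algebra with $\deg\partial^jt=j+\varepsilon$. The second is graded by weight.*

*Proof.* Let $\mathcal A\subset\tilde C$ consist of the $\Gamma$-invariants not involving undifferentiated $c_{\mathfrak h}$. It is a $Q$-stable vertex subalgebra containing $C$. Assign degrees as follows.

- The variables $t$ and the $\Gamma$-invariant components of $o,q,b_{\mathfrak m},c_{\mathfrak m}$ have degree $\varepsilon$. We call them *light*.
- The other components of $s,o,q,b_{\mathfrak m},c_{\mathfrak m}$, and all of $\theta$, have degree $\frac12$.
- $b_{\mathfrak h}$ and $\partial$ have degree $1$, and $c_{\mathfrak h}$ has degree $0$.

Let $\mathcal S^a\mathcal A$ consist of the elements all of whose monomials have degree at least $a$. The degrees of conjugate variables add up to at most $1$, so this filtration satisfies the stated product rule. Each $\mathcal A/\mathcal S^a$ is finite-dimensional.

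By (2) and equivariance, $Q$ preserves the filtration. In $\operatorname{gr}\mathcal A$ the light variables are central. The differential there is the sum of the BRST differential of $\mathfrak h$, acting on the other variables, and the Koszul differential
$$\mathsf d:\quad o\mapsto c_{\mathfrak m}\cdot y,\qquad b_{\mathfrak m}\mapsto d\mu_y(q).$$

Put $\mathcal B=\mathbb C[\partial^jt]\otimes C(\Gamma,N',P)$, graded by the same degrees, and let $\hat{\mathcal B}$ be its completion. The substitution
$$o=0,\quad q=q(s),\quad b_{\mathfrak m}=c_{\mathfrak m}=0$$
defines a filtered map $r:\mathcal A\to\hat{\mathcal B}$. It preserves $k$, and it commutes with $Q_0$ by the properties of $q(s)$.

*Step 1: $\operatorname{gr}r$ is a quasi-isomorphism for $Q_0$.* This map sets $o,q,b_{\mathfrak m},c_{\mathfrak m}$ to zero. Filter both sides by polynomial degree in $x-y,b,c$ and their derivatives. The leading differential is $\mathsf d$ on the source and zero on the target, and $\mathsf d$ cancels exactly the variables that are set to zero.

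*Step 2: $H(\operatorname{gr}\mathcal A,Q)\cong\mathbb C[\partial^jt]\otimes V_y$ as vertex algebras.* The current by which $\xi\in\mathfrak h$ acts on $o,q,b_{\mathfrak m},c_{\mathfrak m}$ is $\mathsf dG_\xi$, where $G_\xi=\pm\langle b_{\mathfrak m},\xi o\rangle$. The fields $G_\xi$ depend equivariantly on $\xi$. They supercommute with each other and with $s,\theta,b_{\mathfrak h},c_{\mathfrak h}$. Hence the substitution $b_\xi\mapsto b_\xi-G_\xi$ defines a homomorphism of differential vertex algebras $\iota:\mathcal B\to\operatorname{gr}\mathcal A$.

This map preserves $k$ and satisfies $\operatorname{gr}r\circ\iota=\mathrm{id}$. By Step 1 it is a quasi-isomorphism for $Q_0$. Filtering by $k$ shows that it is one for $Q$.

*Step 3: $H(C,Q_0)\to H(\mathcal A/\mathcal S^a,Q_0)$ is onto.* The part of $C$ with given $k$ has the form $(\mathbb C[N]\otimes W)^G$ with $W$ finite-dimensional, and $Q_0$ is $\mathbb C[N]^G$-linear on it. By Luna's slice theorem [Lu], its completion $\hat C$ at $[y]$ is $(\mathbb C[[s,q]]\otimes W)^\Gamma$.

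Filter by polynomial degree again. The associated graded complex is as in Step 1, except that undifferentiated $o$ and undifferentiated $c_{\mathfrak m}$ are both absent. So $r:\hat C\to\hat{\mathcal B}$ is a quasi-isomorphism in each $k$-degree. Completion is exact, so $H(C,Q_0)\to H(\mathcal B/\mathcal S^a,Q_0)$ is onto. By Step 1, $r$ identifies this last space with $H(\mathcal A/\mathcal S^a,Q_0)$.

*Step 4: $V\to H(\mathcal A/\mathcal S^a,Q)$ is onto.* Take a $Q$-cocycle in $\mathcal A/\mathcal S^a$. Its lowest $k$-component is a $Q_0$-cocycle. By Step 3 and Lemma 1 it equals $v+Q_0w$, with $v\in\mathcal H$ and $w$ of the same $k$-degree. Subtracting $v+Qw$ raises the lowest $k$-degree, and the process terminates.

Define $\mathcal S^aV$ as the kernel of the map in Step 4. Since this map is onto for all $a$, the connecting maps of the filtration vanish and $\operatorname{gr}V=H(\operatorname{gr}\mathcal A,Q)$. An element of $\mathcal S^aV$ is cohomologous in $\mathcal A$ to an element of $\mathcal S^a\mathcal A$. It lies in $\mathcal D^a$ by Lemma 2(1), because all variables have degree at most $1$. ∎

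Now assume that $V_y$ is $C_2$-cofinite. By Lemma 2(3), the residual Higgs branch is a point. The quasi-isomorphism $\hat C\to\hat{\mathcal B}$, in $k$-degree and ghost number zero, then shows that
$$t\longmapsto[\,y+t+q(t)\,]$$
identifies the germ $(U,0)$ with $(\mathcal M,[y])$. These points of $N$ have closed orbits by Luna's theorem.

Choose polynomials $u_i\in\mathcal H\cap\mathbb C[N]^G$ that vanish at $y$ and have differentials $dt_i$ on $U$. They are sums of quasi-primary vectors, their symbols in $\operatorname{gr}V$ are the $t_i$, and they are local coordinates on $\mathcal M$. Write the pullback of $\frac12\omega(dx,x)$ along $x=y+t+q(t)$ as $\sum\alpha_i(u)\,du_i$.

**Proposition 4.** *For each $d\ge2$ there are an integer $l\ge1$ and polynomials $\alpha_i^d$, equal to $\alpha_i$ up to terms of order at least $d$, such that*
$$E=T-\sum\alpha_i^d(u)\,\partial u_i\quad\text{satisfies}\quad E^l\in F^{l+1}V+\mathcal D^{ld}.$$
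*All products are normally ordered.*

*Proof.* Take $\varepsilon=1/(4d)$. Let $\mathcal L\subset\mathcal A/\mathcal S^{3/2}$ be the span of the monomials in light variables with exactly one derivative. By (2) this is a subcomplex, on which $Q$ acts as $Q_0$ with all other variables set to zero. It contains the images of $T$ and of the products $u^I\partial u_i$. These normally ordered products agree in $\mathcal L$ with the commutative ones, because a contraction adds a derivative.

The cohomology of $\operatorname{gr}\mathcal L$ is spanned by the $t^I\partial t_i$. Hence in $\mathcal L$ we have
$$T=\sum\alpha_i^d(u)\partial u_i+Qw$$
for some polynomials $\alpha^d_i$ and some $w$. Set the ghosts to zero and put $x=y+t+q(t)$. This kills $Qw$, and shows that $\alpha_i^d=\alpha_i$ up to terms of order at least $2d-1$. We also get $E\in\mathcal S^{3/2}V$, and so $E^l\in\mathcal S^{3l/2}V$.

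Choose finitely many homogeneous strong generators $w_\nu$ of $V_y$, of positive weight. They are nilpotent in $R_{V_y}$. The nilradical of a differential algebra over $\mathbb C$ is a differential ideal, so each $\partial^jw_\nu$ is nilpotent in the associated graded of the Li filtration. Hence $V_y$ is spanned by monomials with a bounded number of factors $\partial^jw_\nu$ satisfying $j<8\operatorname{wt}w_\nu$.

It follows that $\operatorname{gr}V$ is spanned by monomials $t^Iv$ in which $v$ has $p$ derivatives and $\deg v\le\frac98p+C_0$, for a constant $C_0$. Lift the generators to $V$, lifting $t_i$ to $u_i$. By Lemma 2(2), such a monomial lifts to $F^pV\cap\mathcal D^{|I|}$.

Expand $E^l$ in these lifts modulo $\mathcal S^{ld}V\subset\mathcal D^{ld}$. Every term has degree at least $3l/2$. For large $l$, a term with $p\le l$ therefore has $\varepsilon|I|\ge\frac38l-C_0\ge l/4$, that is, $|I|\ge ld$. ∎

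## 4. Operator estimates

Let $\mathbb F_j$ denote the weight-$j$ part of $\mathbb F$.

**Lemma 5.** *Let $e\in\mathbb F_h$.*

1. *On $\mathbb F_j$ we have $\|e_m\|\le C_e(1+j+|m|)^h$ and $\|L_m\|\le C(1+|m|)^2(1+j)$.*
2. *Delete from $e_m$ all terms containing an oscillator of frequency greater than $R$. On $\mathbb F_j$ this changes $e_m$ by an operator of norm at most $\eta_R(1+j+|m|)^h$, where $\eta_R\to0$ as $R\to\infty$.*
3. *Fix $z_0\in(0,1)$ and $\eta>0$. There is a constant $C$ such that, for all $\sigma\in\mathbb C$ and all $\psi\in V_n$, the weight-$j$ component of $Y(\Phi_{\sigma y},z_0)\psi$ converges absolutely and has norm at most*
$$z_0^{\,j-n}\exp\big(\eta(n+j)+C|\sigma|(\sqrt n+\sqrt j)\big)\|\psi\|.$$

*Proof.* Consider a derivative of a generator of $\mathbb F$, of weight $w$. Its annihilation modes are $\lambda_r\mathsf a_r$ with $r>0$, where $\mathsf a_r$ is a normalized oscillator and $|\lambda_r|\le Cr^{w-1/2}$. Its creation modes are adjoints of such operators. So $e_m$ is a finite sum of expressions $\sum_pX_p^\dagger X'_{p+m}$. Here $X$ and $X'$ are products of annihilation parts whose weights add up to $h$, and $X_p$ lowers the weight by $p$.

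Suppose $X$ has $l\ge1$ factors, of weights $w_i$ and total weight $w$. For $v\in\mathbb F_j$ and $p\le j$, Cauchy–Schwarz gives
$$\|X_pv\|^2\le C\Big(\sum_{r_1+\dots+r_l=p}\prod r_i^{2w_i-2}\Big)\Big(\sum_{r_1+\dots+r_l=p}r_1\cdots r_l\|\mathsf a_{r_1}\cdots\mathsf a_{r_l}v\|^2\Big).$$
The first factor is at most $Cj^{2w-l}p^{-1}\log^{l-1}(2+p)$. Since $\sum r\,\mathsf a_r^\dagger\mathsf a_r\le L_0$, the sum over $p$ of the second factor is at most $j^l\|v\|^2$. Thus $\sum_p\|X_pv\|^2\le Cj^{2w}\|v\|^2$, and another application of Cauchy–Schwarz bounds $e_m$.

The terms with some $r_i>R$ have $p>R$, where $p^{-1}\log^{l-1}(2+p)$ is small. This proves 2. The operator $L_m$ consists of terms $\mathsf a_r^\dagger\mathsf a_{r+m}$ with coefficients $O(r+|m|)$, together with $O(|m|)$ other quadratic terms with coefficients $O(|m|)$. Its bound follows in the same way.

For 3, by (4) it suffices to treat $\exp(\sigma\hat y)$ on $\mathbb F$. Conjugation by $z_0^{L_0}$ produces the factor $z_0^{j-n}$ and reduces us to $z_0=1$, after rescaling $\sigma$. The operator is then the exponential of the creation part of $\sigma\hat y(1)$ times the exponential of its annihilation part. Up to a constant factor in $\sigma$, the latter is
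$$\exp\Big(\sigma\sum\mathsf a_r\Big)=e^{-\eta L_0}\exp\Big(\sigma\sum e^{-\eta r}\mathsf a_r\Big)e^{\eta L_0}.$$
The particle number is at most $2L_0$. So on weights at most $n$ this has norm at most $\exp(\eta n+C|\sigma|\sqrt n)$, by a termwise estimate. The creation exponential is the adjoint of such an operator. ∎

## 5. A Schwarz lemma on the Higgs branch

For $p\in N/\!/G$, let $\varrho(p)$ be the minimum of $|x|^2$ on the closed orbit over $p$. By Kempf–Ness theory [Sc], $\varrho$ is continuous and proper. We need the standard formula
$$\varrho(p)=\sup_f|f(p)|^{2/\deg f},\tag{5}$$
where $f$ runs over the nonconstant homogeneous invariants bounded by $1$ on the unit ball.

To prove it, suppose $\varrho(p)>1$. The equations $f_i$ of the closed orbit have no common zero near the closed unit ball. So $\sum f_ig_i=1$ there for some holomorphic functions $g_i$. Approximate the $g_i$ by polynomials and average $1-\sum f_ig_i$ over $K$. This gives an invariant that equals $1$ at $p$ and has modulus less than $1$ on the ball. Some homogeneous component of a high power of it is larger at $p$ than anywhere on the ball. This proves "$\le$" in (5) by homogeneity, and "$\ge$" is clear.

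Choose $d_0\ge3$ such that $\mathbb C[N]^G$ is generated in degrees at most $d_0$, and put
$$\kappa=1-2/d_0\in(0,1).$$

Let $\mathbb D$ be the unit disc and $\gamma:\mathbb D\to\mathcal M$ a holomorphic map. Outside a discrete set, $\gamma$ stays in one Luna stratum. There it lifts locally to holomorphic curves $x(z)\in\mu^{-1}(0)$ with closed orbits and constant stabilizer. The function
$$\tau_\gamma=\omega(x',x)$$
does not depend on the lift, because $\mu(x)=0$.

**Lemma 6.** *Suppose $\gamma\not\equiv0$ and $\gamma(0)=0$. Suppose $\tau_\gamma$ extends to a meromorphic function on $\mathbb D$ with no pole outside $0$. Then it has no pole at $0$ either, and for $0<r<1$,*
$$\operatorname*{avg}_{|z|=r}\varrho(\gamma(z))\ \ge\ \frac{2r\,|\tau_\gamma(0)|}{\kappa}.$$

*Proof.* The function $\phi=\log\varrho(\gamma)$ is subharmonic by (5). It satisfies $\phi\le\frac2{d_0}\log|z|+C$ near $0$.

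Let $z_1$ lie outside the discrete set. Change the lift by a holomorphic map into $G$ so that $x(z_1)$ has minimal norm in its orbit and $x'(z_1)$ is orthogonal to $\mathfrak gx(z_1)$. The gradient of $g\mapsto|gx(z)|^2$ at $g=1$ is then $O(|z-z_1|^2)$. The stabilizer type is constant, so the implicit function theorem applies to the minimum and gives $\varrho(\gamma(z))=|x(z)|^2+O(|z-z_1|^3)$. This is the usual description of the Kähler quotient metric. At $z_1$ we obtain
$$\phi_{z\bar z}=\frac{|x|^2|x'|^2-|\langle x',x\rangle|^2}{|x|^4}\ \ge\ |\tau_\gamma|^2e^{-2\phi}.$$

We may assume $\tau_\gamma=\tau_0z^{-m}+\cdots$ with $\tau_0\ne0$ and $m\ge0$, since otherwise there is nothing to prove. Put
$$w(t)=\operatorname*{avg}_{|z|=e^t}\phi-t\qquad(t<0).$$
This function is convex, and the bound on $\phi$ near $0$ gives $w'\ge-\kappa$. Jensen's inequality and Jensen's formula give
$$w''\ge4|\tau_0|^2e^{-2mt-2w}$$
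as measures.

Since $w'$ is bounded below, the right side is integrable at $-\infty$. Also $w\le C-\kappa t$ there, with $\kappa<1$. This forces $m=0$ and $w(t)\to\infty$ as $t\to-\infty$.

On the initial interval where $w'<0$, the inequality shows that $(w')^2+4|\tau_0|^2e^{-2w}$ is nonincreasing. Its limit at $-\infty$ is at most $\kappa^2$. So $e^w\ge2|\tau_0|/\kappa$ on that interval, and everywhere by convexity. Finally, $\operatorname{avg}\varrho(\gamma)\ge\exp(\operatorname{avg}\phi)=re^{w(\log r)}$. ∎

## 6. Proof of Theorem B

If $y=0$, then $V$ is the tensor product of $V_y$ and a $\beta\gamma$-system, and the theorem is clear. So assume $y\ne0$ and that $V_y$ is $C_2$-cofinite.

**Proposition 7.** *Let $e^1,\dots,e^r\in V$ be even, homogeneous and quasi-primary, of positive weight. Suppose their images in $\mathbb C[\mathcal M]$ have no common zero other than $0$. Then $R_V/(e^1,\dots,e^r)$ is finite-dimensional.*

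This implies Theorem B. First take the $e^i$ to lift generators of $\mathbb C[\mathcal M]$. By the graded Nakayama lemma, $R_V$ is a finite module over the algebra they generate. So $R_V$ is finitely generated.

Next suppose $p\in X_V\setminus\mathcal M$. The closure of the $\mathbb C^\times$-orbit of $p$ is a curve meeting $\mathcal M$ only at $0$. Homogeneous equations of this curve contradict the proposition. Hence $X_V=\mathcal M$, and the kernel of $R_V\to\mathbb C[\mathcal M]$ is nilpotent.

We now prove Proposition 7 by contradiction.

### Step 1. The vectors

If the quotient is infinite-dimensional, then for infinitely many $n$ there is a unit vector $\psi\in V_n$ that pairs to zero with $C_2(V)+\sum e^i_{(-1)}V$ under the invariant form. By (3), for every $e$ of weight $h$,
$$Y(e,z)\psi\text{ has a pole of order at most }2h,\text{ and of order less than }2h\text{ if }e=e^i.\tag{6}$$
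The bound $2h$ also holds for every homogeneous component of $\Phi_{\sigma y}$, since $\varphi_{\sigma y}$ kills $C_2(V)$.

Fix $z_0\in(0,1)$ and $a>1$ with
$$z_0^2>\kappa a.\tag{7}$$
Put
$$\Psi=Y(\Phi_{\sigma y},z_0)\psi=\sum_j\Psi_j,\qquad|\sigma|^2=\delta n.$$
The component $\Psi_n$ is an entire function of $\sigma$ with value $\psi$ at $\sigma=0$. So we can choose the phase of $\sigma$ to make $\|\Psi_n\|\ge1$.

By Lemma 5(3), for any $\eta>0$ we can fix $\delta>0$, independent of $n$, such that $\|\Psi_j\|\le z_0^{j-n}e^{2\eta(n+j)}$. For small $\eta$ this bound is less than $1$ when $j\ge an$. So $\|\Psi_j\|$ attains its maximum at some $j_n\le an$. Rescale $\psi$ so that this maximum is $1$.

### Step 2. A commutative limit

Take all limits along a nonprincipal ultrafilter on our set of weights $n$, and put $\sigma_0=\lim\sigma/\sqrt n\neq0$. For $j\in\frac12\mathbb Z$, let $\mathcal F_j$ and $\mathcal E_j$ be the Hilbert ultraproducts of $\mathbb F_{j_n+j}$ and $V_{j_n+j}$. These are the spaces of bounded sequences modulo those whose norms tend to zero.

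On the Hilbert sum $\bigoplus\mathcal F_j$, the operators $\mathbf x_r=\lim n^{-1/2}x_r$ are bounded, commute, and form a family closed under adjoints up to sign. Since $j_n\le an$, their joint spectrum lies in the set $\Omega$ of loops $x(z)=\sum x_rz^{-r-1/2}$ satisfying
$$\gamma_r=\overline{\beta_{-r}},\quad\beta_r=-\overline{\gamma_{-r}}\quad(r>0),\qquad\sum_{r>0}r|x_{-r}|^2\le a.$$
This set is a closed ball in a real subspace of $H^{1/2}(S^1)$, so it is compact in every $L^p$ with $p<\infty$. As $r\ge\frac12$ in the sum,
$$\operatorname*{avg}_{|z|=1}|x(z)|^2=2\sum_{r>0}|x_{-r}|^2\le4a\qquad(x\in\Omega).\tag{8}$$

For $e\in\mathbb F_h$, let $\bar e_m$ be the continuous function on $\Omega$ giving the coefficient of $z^{-m-h}$ in $\bar e(x(z))$. Then
$$\lim n^{-h}e_m=\bar e_m(\mathbf x).\tag{9}$$
Indeed, Lemma 5(2) reduces this to finitely many oscillators. A monomial containing a derivative or an odd variable then has fewer than $2h$ bosonic oscillators, so it contributes $o(n^h)$.

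Let $\mathcal E$ be the space of bounded sequences in $\prod_j\mathcal E_j$, with the supremum norm. The vectors $\Psi$ define a nonzero vector $\boldsymbol\Psi\in\mathcal E$. By Lemma 5(1), the operators
$$\mathbf e_m=\lim n^{-h}e_m\quad(e\in V_h),\qquad\mathbf L_m=\lim n^{-1}L_m$$
are bounded on $\mathcal E$, with norms of polynomial growth in $m$. Note the special normalization of $\mathbf L_m$. Odd fields give zero by (9). The others commute, because the commutator formula loses a power of $n$.

Let $\mathfrak B$ be the unital Banach algebra generated by these operators, modulo the annihilator of $\boldsymbol\Psi$. It is commutative and nonzero, so it has a character $\chi$.

We claim that $\bar e_m\mapsto\chi(\mathbf e_m)$, for cocycles $e$, defines a character of the closed subalgebra $\mathfrak A\subset C(\Omega)$ generated by the $\bar e_m$. Let $p$ be a polynomial in these modes. If $p$ is homogeneous for the total mode index, then (9) and the spectral theorem bound its norm on $\mathcal E$ by $\sup_\Omega|p|$. In general $p^l$ has $O(l)$ homogeneous components. Each is bounded by $\sup_\Omega|p|^l$, because $\Omega$ is invariant under $x_r\mapsto e^{ir\vartheta}x_r$. Taking $l$-th roots gives $|\chi(p)|\le\sup_\Omega|p|$, which proves the claim.

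### Step 3. The curve

Let $v_1,\dots,v_l\in V$ be homogeneous. By locality and the pole bounds of Step 1, for some $D$ independent of $n$ the series
$$\prod_{i<i'}(z_i-z_{i'})^D\prod_iz_i^D(z_i-z_0)^D\ Y(v_1,z_1)\cdots Y(v_l,z_l)\Psi\tag{10}$$
is a polynomial in each weight. We may thus regard these correlators as rational functions.

Divide each field by $n^{\operatorname{wt}v_i}$, or by $n$ when we use the special normalization of $T$. By Lemma 5(1), the coefficients of (10) in weight $j_n+j$ then grow at most polynomially in their degree, uniformly in $n$. So on $\mathbb D^l$ the limit commutes with evaluation and differentiation. The limit of (10) is the same prefactor times
$$\mathbf v_1(z_1)\cdots\mathbf v_l(z_l)\boldsymbol\Psi .$$
Here each $\mathbf v_i(z)$ is a $\mathfrak B$-valued meromorphic function on $\mathbb D$, with poles only at $0$ and $z_0$. In particular, the poles on the diagonals disappear. Normally ordered products are contour integrals of these correlators, so in the limit they become ordinary products.

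Put $\hat e(z)=\chi(\mathbf e(z))$, and let $\hat T(z)$ be the function obtained in the same way from the $\mathbf L_m$. By (9) and Lemma 2(3), the assignment $\bar e\mapsto\hat e$ is an algebra homomorphism on $\mathbb C[N]^G$ that kills the invariants in $(\mu)$. Hence
$$\hat e(z)=\bar e(\gamma(z))$$
for a holomorphic map $\gamma:\mathbb D\setminus\{0,z_0\}\to\mathcal M$.

The Laurent expansions of $Y(e,z)\Psi$ at $0$ and at $z_0$ are
$$Y(\Phi_{\sigma y},z_0)Y(e,z)\psi\qquad\text{and}\qquad Y\big(Y(e,z-z_0)\Phi_{\sigma y},z_0\big)\psi .$$
So $\hat e$ has poles of order at most $2h$ at both points. Using the scaling action on $N$, define
$$\tilde\gamma(z)=g(z)\gamma(z),\qquad g(z)=z\,\frac{z-z_0}{1-z_0z}.$$
Then $\tilde\gamma$ is holomorphic on all of $\mathbb D$. By (6), every $\bar e^i$ vanishes at $\tilde\gamma(0)$. Also $L_0\psi=n\psi$. Therefore
$$\tilde\gamma(0)=0,\qquad\text{and the coefficient of }z^{-2}\text{ in }\hat T\text{ at }0\text{ is }1.\tag{11}$$

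### Step 4. The stress tensor is the Liouville form

Put $\zeta=1/(z-z_0)$. Let $w$ be a vector obtained from $\Phi_{\sigma y}$ by applying modes. Then $Y(w,z_0)\psi$ converges in each weight, being a finite combination of Taylor coefficients of polynomials (10). Let $\Theta$ send the functional $(w,\cdot)$ to this vector. For $v\in V$ define, coefficientwise,
$$\langle v\rangle(\zeta)=\Theta\big(\varphi_{\sigma y}\circ Y(\sigma^{-2L_0}v,\zeta)\big)=\Theta\big(\varphi_y\circ Y(v,\sigma^2\zeta)\,\sigma^{2L_0}\big).$$
The second expression shows that $\langle v\rangle=O(\zeta^{-d})$ for $v\in\mathcal D^d$.

By (3) and associativity, for $e$ quasi-primary of weight $h$ the series $\langle e\rangle$ is the expansion at $z_0$ of
$$\big(i\sigma^{-1}(z-z_0)\big)^{2h}\,Y(e,z)\Psi .$$
The same holds for products of several quasi-primary fields, up to Koszul signs. For a normally ordered monomial in their derivatives, $\langle\cdot\rangle$ is obtained from such a product by differentiation and contour integration in the coordinate $\zeta$. Each derivative carries a factor $\sigma^{-2}$.

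Step 3 now gives three conclusions.

(i) If $v\in F^pV$, each coefficient of $\langle v\rangle$ is $O(n^{-p})$ in each weight $j_n+j$.

(ii) Put $\gamma^\sharp(\zeta)=i\sigma_0^{-1}(z-z_0)\gamma(z)$. Since $v-\varphi_y(v)\in\mathcal D^1$ for all $v$, we have $\gamma^\sharp(\infty)=[y]$. In particular $\tilde\gamma\not\equiv0$.

(iii) For $E$ and $l$ as in Proposition 4, we have $\sigma^{2l}\langle E^l\rangle\to\mathbf E(\zeta)^l\boldsymbol\Psi$. Here $\mathbf E$ is a $\mathfrak B$-valued function with
$$\chi(\mathbf E)=\sigma_0^{-2}(z-z_0)^4\,\hat T(z)-\sum\alpha_i^d\big(u(\gamma^\sharp)\big)\,\partial_\zeta u_i(\gamma^\sharp).$$

Since $E^l\in F^{l+1}V+\mathcal D^{ld}$, conclusion (i) gives $\mathbf E^l=O(\zeta^{-ld})$. So $\chi(\mathbf E)=O(\zeta^{-d})$. This holds for every $d$, with the same $\chi$ and the same $\gamma$. Hence, near $\zeta=\infty$,
$$\sigma_0^{-2}(z-z_0)^4\,\hat T=\tfrac12\omega(\partial_\zeta x^\sharp,x^\sharp),$$
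where $x^\sharp=y+t+q(t)$ lifts $\gamma^\sharp$.

As $dz/d\zeta=-(z-z_0)^2$, this says $\hat T=\frac12\omega(x',x)$ for a lift $x$ of $\gamma$. By analytic continuation,
$$\tau_{\tilde\gamma}=2g^2\hat T .$$
This function is holomorphic at $z_0$, because $\tilde\gamma$ has a holomorphic lift there. So Lemma 6 applies to $\tilde\gamma$. By (11) we have $\tau_{\tilde\gamma}(0)=2g'(0)^2=2z_0^2$, and therefore
$$\operatorname*{avg}_{|z|=r}\varrho(\tilde\gamma(z))\ge4rz_0^2/\kappa\qquad(r<1).\tag{12}$$

### Step 5. The upper bound

The character $\chi$ of the uniform algebra $\mathfrak A$ has a Jensen measure [Gam, Ch. II]. This is a probability measure $\mathsf m$ on $\Omega$ with $\log|\chi(F)|\le\int\log|F|\,d\mathsf m$ for all $F\in\mathfrak A$. It follows that $|\chi(F)|^p\le\int|F|^p\,d\mathsf m$ for all $p>0$.

For a homogeneous invariant $f$ and $z\in\mathbb D$, let $f_z(x)$ be the Poisson integral at $z$ of the function $w\mapsto f(g(w)x(w))$ on the circle. It is a uniformly convergent series in the modes of $f$, so $f_z\in\mathfrak A$. Applying $\chi$ to the Fourier series of $f(g(w)x(w))$ gives the Taylor series of $f(\tilde\gamma)$, by Step 3. So $\chi(f_z)=f(\tilde\gamma(z))$.

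For a finite set of invariants $f$ as in (5), we obtain
$$\operatorname*{avg}_{|z|=r}\max_f|f(\tilde\gamma(z))|^{2/\deg f}\le\int_\Omega\operatorname*{avg}_{|z|=r}\max_f|f_z(x)|^{2/\deg f}\,d\mathsf m(x).$$
The left side increases with $r$, by subharmonicity. Poisson integrals converge in $L^2$ and $|g|=1$ on the circle. So as $r\to1$, the inner average on the right converges boundedly to
$$\operatorname*{avg}_{|w|=1}\max_f|f(x(w))|^{2/\deg f},$$
which is at most $4a$ by (8). Enlarging the finite set and using (5), we get
$$\operatorname*{avg}_{|z|=r}\varrho(\tilde\gamma(z))\le4a\qquad(r<1).$$
Together with (12), this gives $z_0^2\le\kappa a$, contradicting (7). Proposition 7 and Theorem B are proved. ∎

## 7. Proof of Theorem A

Call a gauge datum *Higgsless* if its Higgs branch is a point. This property depends only on the identity component of the group.

Suppose the residual datum at $y$ is not Higgsless. Then there are arbitrarily small $s\in N'\setminus\{0\}$ with closed $\Gamma$-orbit and $\mu_{\mathfrak h}(s)=0$. The projection $\{\mu_{\mathfrak m}(y+s+q)=0\}\to N_y$ is equivariant and étale at the origin. By Luna's fundamental lemma and slice theorem [Lu], the point $y+s+q(s)\in\mu^{-1}(0)$ has a closed $G$-orbit and stabilizer $\Gamma_s\subsetneq\Gamma$. Repeating this, we reach a point whose residual datum is Higgsless and whose stabilizer is contained in the original one.

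By Theorem B, it now suffices to prove two things: abelian Higgsless data are $C_2$-cofinite, and in cases 1 and 2 every Higgsless residual datum is abelian.

**Lemma 8.** *If $(\Gamma,N',P)$ is Higgsless and $\mathfrak h$ is abelian, then $V(\Gamma,N',P)$ is $C_2$-cofinite.*

*Proof.* Call a vertex operator superalgebra of CFT type *good* if it contains an even, integer-graded, $C_2$-cofinite subalgebra with the same conformal vector. We use three facts.

- A good algebra is $C_2$-cofinite. It has finite length over that subalgebra [Hu], and such modules are $C_2$-cofinite [Bu].
- The fixed points of a finite group on a simple good algebra are good. Indeed, its even integer-weight part is simple and $C_2$-cofinite. Finite orbifolds of simple $C_2$-cofinite vertex operator algebras of CFT type are $C_2$-cofinite, by [Mi] for solvable groups and by [Ri] in general.
- Symplectic fermions [Ab], free fermions and positive definite lattice algebras are good, and so are tensor products of good algebras.

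By the second fact we may assume that $\Gamma$ is connected. Let $\pm\lambda_1,\dots,\pm\lambda_r$ be the weights of $N'$. An integer relation among the $\lambda_i$ would give a nonconstant invariant monomial involving at most one coordinate from each conjugate pair. Such a monomial does not vanish on $\mu^{-1}(0)$. So the $\lambda_i$ are linearly independent.

Their common kernel in $\mathfrak h$ acts trivially on $P$ by (1), and contributes a tensor factor of symplectic fermions. We are left with $\mathfrak h=\mathbb C^r$ acting in the standard way on $T^*\mathbb C^r$.

The fermion algebra is a lattice superalgebra $V_{\mathbb Z^m}$, possibly tensored with one neutral fermion. By (1), the currents $J^P_i$ are orthonormal vectors $v_i\in\mathbb Q^m$. Choose an even integer $M>0$ with all $Mv_i\in\mathbb Z^m$. The fermion algebra then contains $V_{M\mathbb Z}^{\otimes r}\otimes V'$ as a conformal subalgebra and as a direct summand for the currents. Here $V'$ is good and commutes with the currents.

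The $U(1)$ reduction of $\beta\gamma\otimes V_{\mathbb Z}$ is the symplectic fermion algebra $\mathsf{SF}$ ([CG]; [AFM, §3.3.2]). Also $V_{M\mathbb Z}=V_{\mathbb Z}^{\mathbb Z/M}$. So our algebra contains $(\mathsf{SF}^{\mathbb Z/M})^{\otimes r}\otimes V'$ as a conformal subalgebra, and is good. ∎

This proves case 3.

**Case 1.** Let $(\Gamma,N',0)$ be a Higgsless residual datum. We may replace $\Gamma$ by its identity component. A symplectic representation has the form $W\oplus W^*$ exactly when each irreducible representation of symplectic type occurs with even multiplicity. Since $N\cong N_y\oplus\mathfrak m\oplus\mathfrak m^*$, it follows that $N'=W'\oplus W'^*$.

We show that $W'=0$. This makes rigorous, in our situation, the expectation of [CDR] that a Higgsless theory has no flavour symmetry.

By (1), the centre of $\mathfrak h$ acts trivially on $N'$. So $\mathfrak h$ acts on $W'$ by traceless matrices, and the current $J=\sum\beta_i\gamma_i$ that scales $W'$ is a cocycle. It satisfies $[J_1,J_{-1}]=-\dim W'$. Choose the Hermitian structure so that $J_0$ is Hermitian, and let $\Pi$ be the orthogonal projection onto the harmonic space $\mathcal H$ of the residual datum. By Lemma 1, $J_m=A_m+B_m$ acts on $\mathcal H$ as $\Pi J_m$.

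The part of $\mathcal H$ with $k$-degree and ghost number zero is isomorphic to $(\mathbb C[N']/(\mu))^\Gamma$, which is finite-dimensional. Let $v$ be a unit vector of maximal weight in it. Then $\Pi B_{-1}v=0$ by maximality, and $A_1v=0$ because $A_1$ lowers $k$. Therefore
$$-\dim W'=\langle J_1^\dagger v,\Pi J_{-1}v\rangle-\langle J_{-1}^\dagger v,\Pi J_1v\rangle=\|\Pi A_{-1}v\|^2+\|\Pi B_1v\|^2\ge0 .$$
So $N'=0$. By (1) the Killing form of $\mathfrak h$ vanishes, and $\mathfrak h$ is abelian.

**Case 2.** Regard the framing as an extra vertex of dimension one. The slice at a closed orbit is again the cotangent bundle of the representation space of a quiver [CB2]. If $\alpha$ is its dimension vector, then $\Gamma=\prod GL(\alpha_i)$, with the factor of one vertex of dimension one omitted.

Assume the residual datum is Higgsless. There is no loop at a vertex with $\alpha_i\ge2$, since a nonzero traceless diagonal matrix on it would give a nonzero point of the Higgs branch. Loops at the other vertices are trivial representations, and we discard them. Condition (1) for $\mathfrak{sl}(\alpha_i)$ gives
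$$\sum_{j\sim i}\alpha_j\ge2\alpha_i\qquad\text{whenever }\alpha_i\ge2,$$
where neighbours are counted with multiplicity.

Suppose some $\alpha_i\ge2$. Take a connected component of the set of such vertices, and let $\alpha'$ be the restriction of $\alpha$ to this component and its neighbours. Then $\sum_{j\sim i}\alpha'_j\ge2\alpha'_i$ for all $i$. So $\alpha'$ lies in the fundamental region. It is a root with $p(\alpha')>0$, where $p$ is one minus the Tits form.

By [CB1, Theorem 1.2], a positive root that is not the dimension vector of a simple module over the preprojective algebra is a sum of at least two positive roots whose values of $p$ add up to at least its own. By induction there is a simple module of dimension at most $\alpha'$ with $p>0$. It is not a vertex simple, as there are no loops. Adding vertex simples to it gives a nonzero closed orbit in $\mu^{-1}(0)$, a contradiction. Hence all $\alpha_i=1$, and $\Gamma$ is a torus. Theorem A is proved. ∎

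**Example: class $\mathcal S$ of type $A_1$.** Take a trivalent graph, with a copy of $SL_2$ for each internal edge and a copy of $(\mathbb C^2)^{\otimes3}$ for each vertex. At each vertex place the vector $e_+^{\otimes3}+e_-^{\otimes3}$. It has minimal norm in its $SL_2^3$-orbit, its stabilizer has abelian Lie algebra, and its three moment maps are the same diagonal matrix. Now apply the Weyl element at one end of each internal edge. The resulting point lies in $\mu^{-1}(0)$, has a closed orbit, and has a stabilizer with abelian Lie algebra. So case 3 applies in every genus.
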